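\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\C}{\mathbb{C}}
\begin{document}
\title{\bf A local Riemann--Roch theorem for measurable metrics and graded linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine almost everywhere the leading asymptotics of the Bergman kernels of an arbitrary birational graded linear series with respect to an arbitrary measurable hermitian metric. No continuity, curvature, Bernstein--Markov or finite generation hypothesis is made. The limit is the determinant of the absolutely continuous curvature of an envelope, restricted to the contact set. At almost every point where it is positive, the rescaled kernel converges to the Bargmann--Fock kernel. The theorem applies to the sections on a subvariety which extend to the ambient variety, and it has a version for partial Bergman kernels. It gives bulk universality for random normal matrices with measurable potentials.
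\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The local Riemann--Roch problem}

Tsuji \cite{Ts} approached the extension of log pluricanonical forms through estimates of Bergman kernels. For a smooth positive metric, the leading term of the Bergman kernel is the top power of the curvature \cite{Ti}. He viewed this as a local Riemann--Roch theorem and conjectured a version for semipositive singular metrics \cite[Section 4.4]{Ts}.

The extension problem leads further. On a subvariety the relevant sections are those which extend, and they form a graded algebra which need not be complete or finitely generated. The residue volume form has poles, and the weights obtained from it need not be plurisubharmonic (psh).

\begin{problem}\label{problem}
Find the pointwise asymptotics of the Bergman kernels of a graded linear series, for a metric on which neither regularity nor positivity is assumed. $\square$
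\end{problem}

For complete linear series and metrics of class $C^{1,1}$, Berman proved almost everywhere convergence on the diagonal \cite{B1} and found the scaling limit \cite{B2}. In \cite{B2} he suggests that $C^{1,1}$ is essentially the weakest regularity for which such a limit can be expected. Ross and Witt Nystr\"om \cite{RWN} treated partial Bergman kernels for smooth metrics and exponentially continuous singularity types.

For continuous metrics the known statements concern weak convergence of measures. See \cite{BBWN} for complete series and \cite{DX} for partial ones; the latter paper remarks that even the formulation of a pointwise result is unclear in that generality. Hisamoto proved weak convergence for restricted series with smooth metrics \cite{H1}, and a volume formula for graded series \cite{H2}.

We solve Problem \ref{problem} outside a set of Lebesgue measure zero, and such a set cannot be avoided. Our results are limited to this analytic part of the programme of \cite{Ts}. They do not address the abundance conjecture, a proof of which is announced in \cite{O}. Nor do they describe the part of the Bergman measure which concentrates on sets of small volume.

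\subsection{Main results}

Let $X$ be a complex projective manifold of dimension $n$ with a smooth volume form $dV$. Let $(L,h_0)$ and $(F,h_F)$ be smooth hermitian line bundles. We write $|\cdot|$ for the induced norms, $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, $\theta=c_1(L,h_0)$ and $\theta_v=\theta+dd^cv$. The set of $\theta$-psh functions is $\PSH(X,\theta)$. We fix three data.

The first is a {\bf measurable metric} $h=h_0e^{-\varphi}$ on $L$. Here $\varphi:X\to(-\infty,+\infty]$ is any Lebesgue measurable function, defined almost everywhere, which is finite on a set of positive measure.

The second is a {\bf moderate measure} $d\mu=g\,dV$. This means that $g$ is measurable and $0<g\le C|e|^{-2}$ almost everywhere, for a nonzero holomorphic section $e$ of some smooth hermitian line bundle.

The third is a sequence of subspaces $V_m\subset H^0(X,mL+F)$ of one of two types. Each comes with a class $\mathcal P\subset\PSH(X,\theta)$.
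\begin{enumerate}
\item[(A)] $F$ is trivial and $(V_m)$ is a {\bf birational graded linear series}: $V_kV_m\subset V_{k+m}$, and $V_m$ defines a birational map onto its image for all large $m$. The class $\mathcal P$ is the $L^1$ closure of the set of finite maxima of functions $\frac1m\log|s|^2$, where $m\ge1$ and $0\ne s\in V_m$.
\item[(B)] $V_m=H^0(X,\mathcal O(mL+F)\otimes\mathcal I(m\psi))$ for some $\psi\in\PSH(X,\theta)$. The class $\mathcal P$ consists of all $v$ with $\mathcal I(tv)\subset\mathcal I(t\psi)$ for every $t>0$.
\end{enumerate}

Let $\mathcal H_m$ be the space of $s\in V_m$ with
\[
\|s\|_m^2:=\int_X|s|^2e^{-m\varphi}d\mu<\infty .
\]
For an orthonormal basis $(s_i)$ of $\mathcal H_m$, put
\[
K_m(x,y)=\sum_i s_i(x)\otimes\overline{s_i(y)},\qquad B_m=\sum_i|s_i|^2e^{-m\varphi}.
\]
The {\bf envelope} $u$ is the largest element of $\mathcal P$ with $u\le\varphi$ almost everywhere (Lemma \ref{env}). If no element of $\mathcal P$ satisfies this inequality, we put $u\equiv-\infty$. We write $T_{\ac}$ for the absolutely continuous part of a positive current $T$. Its powers are taken pointwise.

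\begin{theorem}\label{main}
For all data as above,
\[
\lim_{m\to\infty}m^{-n}B_m\,d\mu=\mathbf 1_{\{u=\varphi\}}\,\frac{(\theta_u)_{\ac}^n}{n!}
\]
holds pointwise almost everywhere on $X$. $\square$
\end{theorem}

We call the set where $u=\varphi$ and $(\theta_u)_{\ac}>0$ the {\bf bulk}. At a point $x$ of the bulk, take coordinates centered at $x$ in which $d\mu$ equals the Lebesgue measure $d\lambda$ at $x$. Write $(\theta_u)_{\ac}(x)=dd^cq$, where $q(z,w)=\sum\Lambda_{jk}z_j\bar w_k$ and $q(z)=q(z,z)$.

\begin{theorem}\label{scaling}
For almost every $x$ in the bulk there are $R_m\to\infty$ and holomorphic frames of $mL+F$ on $\{|z|<R_m/\sqrt m\}$ in which
\[
m^{-n}K_m\Big(\frac z{\sqrt m},\frac w{\sqrt m}\Big)\longrightarrow\frac{\det\Lambda}{\pi^n}\,e^{q(z,w)}
\]
locally uniformly on $\C^n\times\C^n$. The squared $h^mh_F$-norm of the frame times $d\mu/d\lambda$, evaluated at $z/\sqrt m$, tends to $e^{-q(z)}$ in $L^1_{loc}$. $\square$
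\end{theorem}

Here are three special cases.

\medskip\noindent{\bf Extendable sections.} Let $X$ be a submanifold of a projective variety $Z$. Let $L$ be a line bundle on $Z$ whose augmented base locus does not contain $X$. The images of $H^0(Z,mL)\to H^0(X,mL)$ form a series of type (A). So both theorems hold for the Bergman kernels of extendable sections, in particular of extendable log pluricanonical forms. The volume form on $X$ may have algebraic zeros and poles.

\medskip\noindent{\bf Multiplier ideals.} Type (B) gives the pointwise asymptotics of partial Bergman kernels for every singularity type. If moreover $\varphi=\psi$, then $u=\varphi$, and Theorem \ref{main} says that the upper and lower local volumes of \cite[Section 4.3]{Ts} coincide almost everywhere.

\medskip\noindent{\bf Weighted polynomials.} The polynomials on $\C^n$ with exponents in $mP$, for a convex body $P\subset\mathbb R_{\ge0}^n$ with nonempty interior, form a series of type (A) on $\mathbb P^n$. Lebesgue measure is moderate. So the theorems apply to the norms $\int|p|^2e^{-mQ}d\lambda$ with $Q$ measurable. The correlation functions of the associated determinantal point process are determinants of the weighted kernel. By Theorem \ref{scaling} they converge in $L^1_{loc}$, after rescaling at almost every point of the bulk, to those of the Ginibre process. For $n=1$ this is bulk universality for random normal matrices with any measurable confining potential.

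\medskip
There is also a statement for smaller Iitaka dimension.

\begin{corollary}\label{iitaka}
Let $(V_m)$ be any graded linear series of $L$ with $V_m\ne0$ for large $m$, and let $d\mu=dV$. Let $Y$ be a smooth projective model of the field generated by the ratios of elements of the $V_m$, and put $\kappa=\dim Y\ge1$. Suppose that $|s|^2e^{-m\varphi}$ is the pullback of a function on $Y$ for all $m$ and all $s\in V_m$. Then $m^{-\kappa}B_m$ converges almost everywhere to a finite limit, which is given by Theorem \ref{main} on $Y$. $\square$
\end{corollary}

We rescale by $\sqrt m$, following \cite{Bn,B1,B2}. Two difficulties appear. First, the norm controls a section only on the contact set, whose complement may be open and dense, so the sub-mean value inequality gives no bound. We replace it by an iteration over all scales between $m^{-1/2}$ and $1$. Second, the curvature of the envelope need not be strictly positive on any open set, and a solution of a $\bar\partial$-equation need not belong to $V_m$. We deal with this by a cut-off function built from the metric, and by approximating $u$ from below with functions which coincide with it on most of the bulk.

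Section 2 collects known results. Section 3 studies psh functions near almost every point. Sections 4 and 5 contain the upper and the lower estimate. The theorems are proved in Section 6, and Section 7 shows that their form cannot be simplified.

\section{Preliminaries}

\subsection{Non-pluripolar measures}

For $v\in\PSH(X,\theta)$, let $\MA(v)$ be the non-pluripolar product $\langle\theta_v^n\rangle$ and let $M(v)$ be its total mass. Let $P(v,v')$ be the largest $\theta$-psh function below $\min(v,v')$. We use the following results of Witt Nystr\"om \cite{WN} and of Darvas, Di Nezza and Lu \cite{DDL1,DDL2}.

\begin{theorem}\label{ddl}
Let $v,v',v_j\in\PSH(X,\theta)$.
\begin{enumerate}
\item If $v\le v'+C$, then $M(v)\le M(v')$. If $v_j$ increases to $v$ almost everywhere, then $M(v_j)\to M(v)$.
\item If $a:=M(v)+M(v')-M(\max(v,v'))>0$, then $w=P(v,v')$ belongs to $\PSH(X,\theta)$, $M(w)\ge a$, and
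\[
\MA(w)\le\mathbf 1_{\{w=v\}}\MA(v)+\mathbf 1_{\{w=v'\}}\MA(v').
\]
\item If $v\le v'+C$ and $M(v)>0$, then $v''+(b-1)v'\le bv$ for some $b>1$ and $v''\in\PSH(X,\theta)$. $\square$
\end{enumerate}
\end{theorem}

If $M(v)>0$, then $L$ is big. Apply (3) with $v'$ of minimal singularities, and then replace $v'$ by a smaller potential of a K\"ahler current. This gives the form of Kodaira's lemma used in \cite{DX}:
\begin{equation}\label{kod}
M(v)>0\ \Longrightarrow\ \text{there is $\eta\le v$ such that $\theta_\eta$ is a K\"ahler current.}
\end{equation}

We also use the theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK} in the following form. If psh functions $v_j$ converge in $L^1_{loc}$ to a smooth function $q$, then
\begin{equation}\label{dk}
e^{-v_j}\to e^{-q}\quad\text{in }L^1_{loc}.
\end{equation}

\subsection{The envelope}

In case (B), a function $v$ belongs to $\mathcal P$ exactly when its generic Lelong numbers satisfy $\nu(v,E)\ge\nu(\psi,E)$ for every prime divisor $E$ over $X$ \cite[Section 2.1]{DX}. So in both cases $\mathcal P$ is closed in $L^1$ and stable under finite maxima.

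\begin{lemma}\label{env}
\begin{enumerate}
\item There is $C$ such that $\sup_X|s|^2\le e^{Cm}\|s\|_m^2$ for all $m\ge1$ and $s\in\mathcal H_m$.
\item The set $\{v\in\mathcal P: v\le\varphi\text{ a.e.}\}$ is empty or has a largest element $u$.
\item $B_m\to0$ exponentially at almost every point of $\{u<\varphi\}$. $\square$
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Choose a set $A$ of positive measure on which $\varphi$ and $1/g$ are bounded above. Quasi-psh functions $v$ with a fixed lower bound on $dd^cv$ satisfy $\int_X(\sup v-v)\,dV\le C$. Hence $\sup v$ exceeds the mean of $v$ on $A$ by a bounded amount. Applying this to $v=\frac1m\log|s|^2$ and using Jensen's inequality gives (1).

The same observation shows that the set in (2) is uniformly bounded above. It is closed and stable under maxima, so an element maximizing $\int v\,dV$ exists and is the largest one.

For (3), put $v_m=\frac1m\log\max_i|s_i|^2$. By (1) these functions are uniformly bounded above. The decreasing limit $v$ of $(\sup_{m\ge j}v_m)^*$ equals $\limsup v_m$ almost everywhere. It is identically $-\infty$ or belongs to $\mathcal P$. This is clear in case (A). In case (B) it follows from $\mathrm{ord}_Es_i\ge m\,\nu(\psi,E)-C_E$ and the upper semicontinuity of Lelong numbers.

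Since $\int B_md\mu=O(m^n)$, the series $\sum m^{-n-2}B_m$ converges almost everywhere. Hence $v\le\varphi$ almost everywhere, and so $v\le u$. Therefore $\limsup\frac1m\log B_m\le u-\varphi$ almost everywhere. $\square$

\section{Rescaling of plurisubharmonic functions}

Write $\mathbb B_r$ for the ball of radius $r$ about $0\in\C^n$. We say that $0$ is a {\bf regular point} of a psh function $v$ if there is a matrix $\Lambda$ such that the total variations of the measures $v_{j\bar k}-\Lambda_{jk}\lambda$ on $\mathbb B_r$ are $o(r^{2n})$. By the differentiation theorem for measures, almost every point is regular, and $\Lambda$ is the density of the absolutely continuous part of the complex Hessian. Put $q=\sum\Lambda_{jk}z_j\bar z_k$.

\subsection{Convergence in $L^1$}

\begin{lemma}\label{blow}
Let $0$ be a regular point of $v$. Then $v(0)>-\infty$. Moreover there are pluriharmonic functions $p_r$, defined on balls which exhaust $\C^n$ as $r\to0$, such that
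\[
v_r(z):=r^{-2}v(rz)-p_r(z)
\]
satisfies $v_r(0)=0$ and $v_r\to q$ in $L^1_{loc}(\C^n)$. $\square$
\end{lemma}

\noindent{\bf Proof.} By a diagonal argument it suffices to work on a fixed ball $\mathbb B_R$. Put $a_r=r^{-2}v(r\,\cdot)-q$. The complex Hessian of $a_r$ has total variation at most $\varepsilon_rt^{2n}$ on $\mathbb B_t$ for all $t\le R$, where $\varepsilon_r\to0$.

Let $N_r$ be the Newtonian potential with $\Delta N_r=\mathbf 1_{\mathbb B_R}\Delta a_r$. Then $N_r\to0$ in $L^1(\mathbb B_R)$. The integral defining $N_r(0)$ converges absolutely and tends to $0$. We have $a_r=N_r+H_r$ almost everywhere with $H_r$ harmonic. Taking means over small balls shows that this equality also holds at $0$. In particular $v(0)$ is finite.

The coefficients of $dd^cH_r$ are harmonic and tend to $0$ as distributions, hence in $C^\infty(\mathbb B_R)$. By the $dd^c$-lemma and the open mapping theorem, $dd^cH_r=dd^cb_r$ with $b_r$ real and $b_r\to0$ in $C^\infty(\mathbb B_R)$. Take $p_r=H_r-b_r+N_r(0)+b_r(0)$. $\square$

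\begin{lemma}\label{contact}
Let $v'\le v$ be psh. Suppose that $0$ is regular for both, that $v'(0)=v(0)$, and that $0$ is a density point of $\{v'=v\}$. Then $q'=q$, and the functions $p_r$ chosen for $v$ also serve for $v'$. In particular $(dd^cv')_{\ac}=(dd^cv)_{\ac}$ almost everywhere on $\{v'=v\}$. $\square$
\end{lemma}

\noindent{\bf Proof.} The function $P_r=p_r-p'_r$ vanishes at $0$, and
\[
v_r-v'_r+P_r=r^{-2}(v-v')(r\,\cdot)\ge0 .
\]
So the negative part of $P_r$ is bounded in $L^1$ on each ball. Since $P_r$ has mean zero on balls about $0$, the $P_r$ form a normal family. The right hand side tends to $0$ locally in measure, so every limit of $P_r$ equals $q'-q$. A pluriharmonic hermitian form is zero. $\square$

\medskip
Let $v$ be locally bounded and $T=dd^cv$. The mollifications of $T$ tend to $T_{\ac}$ almost everywhere. Bedford--Taylor continuity \cite{BT} and Fatou's lemma therefore give
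\begin{equation}\label{acb}
T^k\ge T_{\ac}^k\qquad(1\le k\le n).
\end{equation}
Truncating local potentials and using Lemma \ref{contact}, we obtain
\begin{equation}\label{acu}
\MA(v)\ge(\theta_v)_{\ac}^n\qquad\text{for all }v\in\PSH(X,\theta).
\end{equation}

\subsection{Convergence in capacity}

The set on which a rescaled function lies far below $q$ is small in the sense of pluripotential theory. The last step of the proof is a use of the comparison principle in the manner of \cite{X}.

\begin{lemma}\label{cap}
Let $v_j$ be psh on $\mathbb B_{R+3}$. Suppose that $v_j\to q$ in $L^1$ and that $(dd^cv_j)_{\ac}\to dd^cq$ in measure. Then there are psh functions $-1\le H_j\le0$ on $\mathbb B_{R+2}$ such that $H_j\to0$ in $L^1$ and $H_j=-1$ on the open set $O_j=\mathbb B_R\cap\{v_j<q-1\}$. $\square$
\end{lemma}

\noindent{\bf Proof.} Replacing $v_j$ by $\max(v_j,q-2)$ does not change $O_j$, and it preserves the hypotheses by Lemma \ref{contact}. So we may assume that $v_j\ge q-2$. Then the $v_j$ are locally uniformly bounded. Put $T_j=dd^cv_j$ and $T=dd^cq$.

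We claim that $T_j^k\to T^k$ locally in total variation for $0\le k\le n$. This is trivial for $k=0$. If it holds for $k$, then $v_jT_j^k\to qT^k$, and so $T_j^{k+1}\to T^{k+1}$ weakly. By (\ref{acb}),
\[
T_j^{k+1}=(T_j)_{\ac}^{k+1}+Z_j,\qquad Z_j\ge0,
\]
and the first term tends to $T^{k+1}$ in measure. Integrate the traces against a nonnegative test function. Fatou's lemma shows that the mass of $Z_j$ tends locally to $0$. Scheff\'e's lemma shows that the trace of the first term converges in $L^1_{loc}$. The trace dominates the coefficients, so the claim follows for $k+1$.

Choose a smooth convex $\beta\ge0$ which vanishes on $\mathbb B_R$ and exceeds $2$ outside $\mathbb B_{R+1}$. For a psh function $-1\le w\le0$ on $\mathbb B_{R+2}$, put
\[
U=\{v_j+\beta<q+(w-1)/2\}.
\]
Then $O_j\subset U\subset A_j:=\mathbb B_{R+1}\cap\{v_j<q-1/2\}$. The comparison principle \cite{BT} gives
\[
2^{-n}\int_{O_j}(dd^cw)^n\le\int_{A_j}(T_j+dd^c\beta)^n .
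\]
The right hand side tends to $0$, by the claim and because $\lambda(A_j)\to0$. Hence the capacity of $O_j$ in $\mathbb B_{R+2}$ tends to $0$.

Let $H_j$ be the relative extremal function of $O_j$. Its Monge--Amp\`ere mass is this capacity \cite{BT}, and $\int|H_j|^nd\lambda\le C\int(dd^cH_j)^n$ by \cite{Bl}. $\square$

\subsection{Rescaled sections}\label{setup}

We call $x\in X$ {\bf good} if the following hold: $u(x)=\varphi(x)$; $x$ is a density point of $\{u=\varphi\}$; $x$ is regular for the local weight $\tilde u$ of $h_0e^{-u}$; $e(x)\ne0$; and $x$ is a Lebesgue point of $g$ with $g(x)>0$. Almost every point of $\{u=\varphi\}$ is good.

Fix a good point $x$. Take coordinates centered at $x$ with $d\mu=d\lambda$ at $x$, and a frame of $F$ of norm $1$ at $x$. We regard sections near $x$ as functions. Put $r=m^{-1/2}$, and write the function $p_r$ of Lemma \ref{blow} for $\tilde u$ as $2\,\mathrm{Re}\,g_m$ with $g_m$ holomorphic. Define
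\[
u_m(z)=m\tilde u(rz)-2\,\mathrm{Re}\,g_m(z),\qquad (T_ms)(z)=m^{-n/2}s(rz)e^{-g_m(z)}.
\]
Then $u_m\to q$ in $L^1_{loc}$ and $u_m(0)=0$. For fixed $R$ and large $m$,
\begin{equation}\label{norm}
\int_{\mathbb B_{Rr}}|s|^2e^{-m\varphi}d\mu=\int_{\mathbb B_R}|T_ms|^2e^{-u_m}\gamma_m\,d\lambda ,
\end{equation}
where the functions $\gamma_m\ge0$ are uniformly bounded and tend to $1$ in measure. Moreover
\begin{equation}\label{ext}
m^{-n}B_m(x)=\sup\{|T_ms(0)|^2: s\in\mathcal H_m,\ \|s\|_m\le1\}.
\end{equation}

Let $\mathcal F$ be the space of entire functions with $\|f\|_q^2=\int|f|^2e^{-q}d\lambda<\infty$. It is zero if $q$ is degenerate. Otherwise the polynomials are dense in it, and its reproducing kernel is $K(z,w)=\pi^{-n}\det\Lambda\,e^{q(z,w)}$.

\section{Upper estimate}

\begin{proposition}\label{upper}
Let $x$ be good, and let $s_m\in\mathcal H_m$ satisfy $\|s_m\|_m\le1$. Then $T_ms_m$ is locally uniformly bounded, and the limit $f$ of any convergent subsequence satisfies $\|f\|_q\le1$. $\square$
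\end{proposition}

\noindent{\bf Proof.} All constants are independent of $m$ and $t$. Fix $p>1$ with $p(n-1)<n$. Near $x$ put
\[
G=\log^+\big(m^{-n}|s_m|^2e^{-m\tilde u}\big),\qquad a(t)=\Big(\frac1{\lambda(\mathbb B_t)}\int_{\mathbb B_t}G^pd\lambda\Big)^{1/p}.
\]
Since $G+m\tilde u$ is subharmonic, $\Delta G\ge-m\Delta\tilde u$. Since $x$ is regular, $\Delta\tilde u(\mathbb B_t)\le Ct^{2n}$.

Let $U\ge0$ be the Green potential of $m\Delta\tilde u$ in $\mathbb B_{2t}$. By the choice of $p$, its $L^p$ mean on $\mathbb B_{2t}$ is at most $Cmt^2$. The function $G-U$ is subharmonic as a distribution, and it is at most $G$. Therefore
\begin{equation}\label{one}
a(t)\le Cmt^2+\frac C{\lambda(\mathbb B_{2t})}\int_{\mathbb B_{2t}}G\,d\lambda .
\end{equation}

We split the last integral along $A=\{u=\varphi,\ g>g(x)/2\}$, which has density $1$ at $x$. Since $\log^+y\le y$ and $\|s_m\|_m\le1$, the part over $A$ contributes at most $C(mt^2)^{-n}$. Let $\delta(t)$ be the proportion of $\mathbb B_t$ lying outside $A$. By H\"older's inequality, the other part contributes at most $C\delta(2t)^{1-1/p}a(2t)$. Hence there is $t_0>0$ such that
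\begin{equation}\label{iter}
a(t)\le Cmt^2+\tfrac18\,a(2t)\qquad(m^{-1/2}\le t\le t_0).
\end{equation}

By Lemma \ref{env}(1) and $\tilde u\in L^p_{loc}$, we have $a(t)\le Cm$ for $t_0\le t\le2t_0$. Iterate (\ref{iter}) until $t_0<2^kt\le2t_0$. Since $8^{-k}\le(t/t_0)^2$, we get
\[
a(t)\le Cmt^2\sum_{i\ge0}2^{-i}+C\,8^{-k}m\le C'mt^2 .
\]

Take $t=Rm^{-1/2}$ with $R\ge1$. We find that $\log^+(|T_ms_m|^2e^{-u_m})$ is bounded in $L^1(\mathbb B_R)$. The $u_m$ are uniformly bounded above on $\mathbb B_R$. So the subharmonic functions $\log^+|T_ms_m|^2$ are bounded in $L^1(\mathbb B_R)$, and hence uniformly bounded on $\mathbb B_{R/2}$. The inequality $\|f\|_q\le1$ follows from (\ref{norm}) and Fatou's lemma. $\square$

\section{Lower estimate}

\subsection{Construction of sections}

We obtain the curvature needed for a cut-off by adding a convex function of the same quantity to the weight. This device goes back to Donnelly and Fefferman \cite{DF}.

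\begin{proposition}\label{lower}
Let $w\in\PSH(X,\theta)$ satisfy $w\le u$ and $M(w)>0$. Let $e'$ be a nonzero section of a smooth hermitian line bundle. For almost every $x$ in the bulk with $w(x)=u(x)$, and every $f\in\mathcal F$, there are
\[
s_m\in H^0\big(X,\mathcal O(mL+F)\otimes\mathcal I(mw+\log|e'|^2)\big)
\]
such that $T_ms_m\to f$ locally uniformly and $\limsup\|s_m\|_m\le\|f\|_q$. $\square$
\end{proposition}

\noindent{\bf Proof.} By a diagonal argument we may assume that $f$ is a polynomial.

\medskip\noindent{\it Step 1: the metric.} Normalize $|e|,|e'|\le1$. By (\ref{kod}), after adding a small multiple of $\log|ee'|^2$, we find $\varepsilon>0$ and
\[
\eta\le w+\varepsilon\log|ee'|^2
\]
such that $\theta_\eta$ is a K\"ahler current. Fix $N\ge1/\varepsilon$ so large that $N\theta_\eta+c_1(F-K_X,h_F\,dV)\ge0$. For $m>N$ put
\[
\Phi_m=(m-N)w+N\eta\le mw+\log|ee'|^2,\qquad [s]_m^2=\int_X|s|^2e^{-\Phi_m}dV .
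\]
Then $\|s\|_m\le C[s]_m$ for every measurable section $s$. Also $[\,\cdot\,]_m$ is the $L^2$ norm of $n$-forms with values in $mL+F-K_X$, for a metric with semipositive curvature current.

Let $x$ be a good point of the bulk with $\eta(x)>-\infty$, at which Lemma \ref{contact} applies to the local weights $\tilde w\le\tilde u$. The local weight of our metric is $(m-N)\tilde w+\tau$, where $\tau$ is psh, independent of $m$ and finite at $x$. Put $c=\tau(0)-N\tilde w(0)$ and
\[
v_m(z)=(m-N)\tilde w(rz)+\tau(rz)-2\,\mathrm{Re}\,g_m(z)-c .
\]
By upper semicontinuity and the sub-mean value inequality, $\tau(r\,\cdot)\to\tau(0)$ and $\tilde w(r\,\cdot)\to\tilde w(0)$ in $L^1_{loc}$. With Lemma \ref{contact} this gives $v_m\to q$ in $L^1_{loc}$. The mass of $dd^c\tau(r\,\cdot)$ tends locally to $0$, and $x$ is regular for $\tilde w$. So $dd^cv_m\to dd^cq$ locally in total variation.

In the rescaled coordinate $z$, the integrand of $[s]_m^2$ is $e^{-c}|T_ms|^2e^{-v_m}d\lambda$.

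Fix $S>1$, put $D=\{q<2S+7\}$, and choose $R$ with $\bar D\subset\mathbb B_R$. Let $H_m$ be given by Lemma \ref{cap}. Let $f_m$ be the measurable section which satisfies $T_mf_m=f$ on $D$ and vanishes elsewhere. By (\ref{dk}) and (\ref{norm}), $[f_m]_m<\infty$ for large $m$, and
\begin{equation}\label{fm}
\limsup\|f_m\|_m\le\|f\|_q .
\end{equation}

\noindent{\it Step 2: the cut-off.} Choose an affine Zariski open neighbourhood $X^\circ$ of $x$ on which $L$, $F$ and $K_X$ are trivial. Fix a large $m$. On $X^\circ$ the weight of our metric is the decreasing limit, as $\delta\to0$, of smooth strictly psh functions $\Psi^\delta$ \cite{FN}. Let $v^\delta\searrow v_m$ be the corresponding functions of $z$.

The set $\bar D\cap\{v^\delta\le q-2\}$ is a compact subset of the open set $\mathbb B_R\cap\{v_m<q-1\}$. So we can choose mollifications $H^\delta\le0$ of $H_m$ which equal $-1$ on it and tend to $H_m$ pointwise. On $D$ put
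\[
\rho=\tfrac12q+S+(S+4)H^\delta-v^\delta .
\]
On $\{v^\delta>q-3\}$ we have $\rho<S+3-q/2$. On $\{q-3<v^\delta<q-2\}$ we have $\rho<-1$.

Let $\chi$ be a smooth function with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $0\le\chi'\le2$. Put $k(t)=\int_0^t\chi$. Define $\hat\chi=\chi(\rho)$ and $\hat k=k(\rho)$ on $D\cap\{v^\delta>q-3\}$, and extend both by zero. The two inequalities above show that $\hat\chi$ and $\hat k$ are smooth with compact support in $D$, and that $0\le\hat k\le S+3$. On $D\cap\{v^\delta>q-3\}$,
\[
dd^c(v^\delta+\hat k)=(1-\hat\chi)\,dd^cv^\delta+\hat\chi\,dd^c\big(\tfrac12q+(S+4)H^\delta\big)+\chi'(\rho)\,d\rho\wedge d^c\rho .
\]
Thus $\Psi^\delta+\hat k$ is strictly psh on $X^\circ$. The squared norm of $\bar\partial\hat\chi$ with respect to its Levi form is at most $\chi'(\rho)\le2$, and it vanishes where $\hat\chi=1$.

\medskip\noindent{\it Step 3: the $\bar\partial$-equation.} We apply the H\"ormander--Demailly estimate \cite{De} on the Stein manifold $X^\circ$, with the weight $\Psi^\delta+\hat k$. It gives a solution of $\bar\partial\sigma=\bar\partial(\hat\chi f_m)$ whose squared norm for the weight $\Psi^\delta$ is at most
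\[
2e^{S+3-c}\int_{D\cap\{\hat\chi<1\}}|f|^2e^{-v_m}d\lambda .
\]
The section $\hat\chi f_m-\sigma$ is holomorphic. At each point of
\[
G_m=D\cap\{v_m>q-3\}\cap\{\tfrac12q+S+(S+4)H_m-v_m>1\}
\]
we have $\hat\chi=1$ for small $\delta$. Let $\delta\to0$ and use Montel's theorem, Fatou's lemma and dominated convergence. We obtain a holomorphic section $s_m$ on $X^\circ$ with
\begin{equation}\label{err}
[s_m-f_m]_m^2\le C_0e^S\int_{D\setminus G_m}|f|^2e^{-v_m}d\lambda ,
\end{equation}
where $C_0$ is independent of $S$ and $m$. Since $[s_m]_m<\infty$, the section extends to $X$ and lies in the required multiplier ideal.

As $m\to\infty$, the indicator function of $G_m$ tends in measure to that of $\{q<2S-2\}$. By (\ref{dk}) and (\ref{err}),
\[
\limsup_{m\to\infty}\,[s_m-f_m]_m^2\le\epsilon(S):=C_0e^S\int_{\{q\ge2S-2\}}|f|^2e^{-q}d\lambda .
\]
Since $f$ is a polynomial, $\epsilon(S)\to0$ as $S\to\infty$.

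By (\ref{fm}), $\limsup\|s_m\|_m\le\|f\|_q+C\epsilon(S)^{1/2}$. On a fixed ball contained in $D$, the $v_m$ are bounded above independently of $S$. So the upper limit of the $L^2$ norm of $T_ms_m-f$ on that ball is $O(\epsilon(S)^{1/2})$. Letting $S$ tend slowly to infinity with $m$ finishes the proof. $\square$

\subsection{Membership in a graded linear series}

In this subsection $(V_m)$ is of type (A). For a basis $(t_i)$ of $V_k$ put $\psi_k=\frac1k\log\sum|t_i|^2$.

\begin{lemma}\label{member}
Suppose that $V_k$ defines a birational map. Then there is a nonzero section $e'$ of some line bundle such that, for all large $m$,
\[
H^0\big(X,\mathcal O(mL)\otimes\mathcal I(m\psi_k+\log|e'|^2)\big)\subset V_m .\quad\square
\]
\end{lemma}

\noindent{\bf Proof.} Let $\pi:X'\to X$ resolve the base ideal of $V_k$. Write $\pi^*(kL)=A+E$, with moving part $A$ and fixed part $E$. The algebra $\mathcal R$ generated by $V_k$ is the homogeneous coordinate ring of the birational image of $X'$.

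In each residue class modulo $k$ choose $m_0$ and $0\ne t\in V_{m_0}$. The graded $\mathcal R$-module
\[
\mathcal M=\bigoplus_{\ell\ge0}H^0(X',\ell A+m_0\pi^*L)
\]
is finitely generated, and it has rank one by birationality. So $b\,\mathcal M\subset\mathcal R\,t$ for some nonzero homogeneous $b\in\mathcal R$. Let $E_1$ be the sum of the divisors of the $k$ sections $\pi^*b$. For large $m$, every $s\in H^0(X,mL)$ with
\begin{equation}\label{div}
\mathrm{div}(\pi^*s)\ge\tfrac mk\,E+E_1
\end{equation}
belongs to $b\,\mathcal M$ for the relevant residue class, and hence to $V_m$.

Choose $e'$ with $\mathrm{div}(\pi^*e')\ge E_1+K_{X'/X}+(E+E_1)_{\rm red}$. The integrability of $|s|^2e^{-m\psi_k}|e'|^{-2}$ at the general points of the components of $E+E_1$ then implies (\ref{div}). $\square$

\begin{lemma}\label{exhaust}
Suppose that $M(u)>0$, and let $\varepsilon>0$. There are $k$ as in Lemma \ref{member}, a constant $C$ and $w\in\PSH(X,\theta)$ such that
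\[
w\le\min(u,\psi_k+C),\qquad M(w)>0,\qquad\MA(u)(\{w<u\})<\varepsilon.\quad\square
\]
\end{lemma}

\noindent{\bf Proof.} Put
\[
\phi_k=\sup\Big\{\tfrac1k\log|s|^2: s\in V_k,\ \sup|s|\le1\Big\},\qquad\phi=(\sup_k\phi_k)^* .
\]
The difference $\phi_k-\psi_k$ is bounded, and $\phi_{j!}$ increases to $\phi$ almost everywhere. Every $v\in\mathcal P$ satisfies $v\le\phi+\sup v$. Indeed this holds for the finite maxima which define $\mathcal P$, and $\sup$ is continuous on $\PSH(X,\theta)$.

By Theorem \ref{ddl}(1) we can choose a large $k$ with
\[
\delta:=M(\phi)-M(\psi_k)<\min(\varepsilon/2,M(u)).
\]
Also $M(\max(u,\psi_k+C))\le M(\phi)$ for every $C$. Theorem \ref{ddl}(2) applies to $w=P(u,\psi_k+C)$ and gives
\[
0<M(u)-\delta\le M(w)\le\MA(u)(\{w=u\})+\MA(\psi_k)(\{\psi_k\le\sup u-C\}).
\]
The last term is less than $\varepsilon/2$ for large $C$. $\square$

\section{Proofs of the main results}

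\noindent{\bf Proof of Theorems \ref{main} and \ref{scaling}.} On $\{u<\varphi\}$ the limit is zero almost everywhere by Lemma \ref{env}(3). At a good point where $q$ is degenerate we have $\mathcal F=0$, and the limit is zero by Proposition \ref{upper} and (\ref{ext}).

It remains to treat the bulk, which we may assume to have positive measure. Then $M(u)>0$ by (\ref{acu}). We claim that almost every point of the bulk has the following property:
\begin{enumerate}
\item[($*$)] for every $f\in\mathcal F$ there are $s_m\in\mathcal H_m$ with $T_ms_m\to f$ locally uniformly and $\limsup\|s_m\|_m\le\|f\|_q$.
\end{enumerate}

In case (B), apply Proposition \ref{lower} with $w=u$ and $e'=1$, and use $\mathcal I(mu)\subset\mathcal I(m\psi)$.

In case (A), take $w$ and $k$ from Lemma \ref{exhaust} and $e'$ from Lemma \ref{member}. Proposition \ref{lower} gives ($*$) at almost every point of the bulk where $w=u$. By (\ref{acu}), the integral of $(\theta_u)_{\ac}^n$ over the rest of the bulk is less than $\varepsilon$. This density is positive on the bulk and $\varepsilon$ is arbitrary, so the claim follows.

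Fix a good point with property ($*$), and let $\zeta\in\C^n$. Let $\sigma_m\in\mathcal H_m$ represent the functional $s\mapsto T_ms(\zeta)$. Then $T_m\sigma_m(z)$ is the rescaled kernel of Theorem \ref{scaling} at $(z,\zeta)$, in the frame obtained from the fixed one by multiplying by $e^{g_m(\sqrt m\,\cdot)}$.

Proposition \ref{upper} gives $\limsup\|\sigma_m\|_m^2\le K(\zeta,\zeta)$. Property ($*$) for $f=K(\cdot,\zeta)$ gives the opposite inequality for the lower limit. Hence
\[
T_m\sigma_m(\zeta)=\|\sigma_m\|_m^2\longrightarrow K(\zeta,\zeta).
\]
For $\zeta=0$ this is Theorem \ref{main}, by (\ref{ext}) and the identity $(dd^cq)^n/n!=\pi^{-n}\det\Lambda\,d\lambda$.

By Proposition \ref{upper}, every subsequential limit $f$ of $T_m\sigma_m$ satisfies
\[
\|f\|_q^2\le K(\zeta,\zeta)=f(\zeta).
\]
This forces $f=K(\cdot,\zeta)$. The same proposition shows that the rescaled kernels are locally uniformly bounded in both variables, so the convergence is locally uniform. The last assertion of Theorem \ref{scaling} says that $e^{-u_m}\gamma_m\to e^{-q}$ in $L^1_{loc}$, which follows from (\ref{dk}). $\square$

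\medskip\noindent{\bf Proof of Corollary \ref{iitaka}.} Resolve $X\dashrightarrow Y$ to a morphism $\Phi:X'\to Y$. Let $s_0$ be a rational section of $L$ which is a ratio of nonzero elements of $V_{j+1}$ and $V_j$. Then $V_m=s_0^m\,\Phi^*V'_m$ with $V'_m\subset\C(Y)$.

Every prime divisor of $Y$ is dominated by a prime divisor of $X'$. Hence the poles of $V'_m$ are bounded by $mD$ for a fixed divisor $D$, and $(V'_m)$ is a birational graded linear series of $\mathcal O_Y(D)$. By hypothesis $|s_0|^2e^{-\varphi}$ descends to $Y$ and defines a measurable metric on $\mathcal O_Y(D)$. The function $B_m$ is the pullback of the Bergman function of $V'_m$ for this metric and the measure $\Phi_*dV$.

It remains to check that $\Phi_*dV$ is moderate. Let $\omega$ be a K\"ahler form on $X'$ and $dV_Y$ a smooth volume form on $Y$. Let $e$ vanish to high order on the critical values of $\Phi$. By the Nullstellensatz,
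\[
|\Phi^*e|^2\,\omega^n\le C\,\Phi^*dV_Y\wedge\omega^{n-\kappa}.
\]
Integration over the fibres gives $\Phi_*dV\le C|e|^{-2}dV_Y$. $\square$

\section{Examples}

\begin{example}\rm
The exceptional set in Theorem \ref{main} cannot be removed. On $\mathcal O(1)\to\mathbb P^1$ take the complete series and a rotation invariant smooth volume form equal to $d\lambda$ at $0$. Take a rotation invariant semipositive metric, locally bounded away from $0$, whose weight near $0$ is
\[
t\,a(t),\qquad t=|z|^2,\quad a(t)=2+\sin\log\log(1/t).
\]
The monomials are orthogonal, and $a$ varies slowly, so
\[
B_m(0)^{-1}=\frac{\pi+o(1)}{m\,a(1/m)} .
\]
Thus $m^{-1}B_m(0)$ oscillates between $1/\pi$ and $3/\pi$. $\square$
\end{example}

\begin{example}\rm
The factor $\mathbf 1_{\{u=\varphi\}}$ cannot be removed. Take the complete series with $\theta>0$, and let $d\mu=dV$ have mass $1$. Let $(\xi_i)$ be dense in the nonnegative continuous functions on $X$.

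The set $\{v\in\PSH(X,\theta):|\sup v|\le j\}$ is compact in $L^1$. So there is a finely distributed set $A_j$ of measure $4^{-j}$ such that
\[
\Big|\int v\,\xi_i\,(4^j\mathbf 1_{A_j}-1)\,dV\Big|\le\frac1j
\]
for all $v$ in this set and all $i\le j$.

Put $\varphi=0$ on $A=\bigcup_{j\ge1}A_j$ and $\varphi=+\infty$ elsewhere. If $v\le0$ almost everywhere on $A$, then $\int v\,\xi_i\,dV\le0$ for all $i$, and so $v\le0$. Hence $u=0$ and $\theta_u^n>0$ everywhere. But $B_m=0$ outside $A$, on a set of measure at least $2/3$. $\square$
\end{example}

\end{document}
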